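\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{cor}[theo]{Corollary}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\Sph{\mathbb{S}}
\def\Db{\overline{\mathbb{D}}}
\def\SL{\mathsf{SL}}
\def\PSL{\mathsf{PSL}}
\def\SO{\mathsf{SO}}
\def\OO{\mathsf{O}}
\def\slt{\mathfrak{sl}(2,\R)}
\def\so{\mathfrak{so}}
\def\Eh{\widehat{\mathsf{Ein}}}
\def\Et{\widetilde{\mathsf{Ein}}}
\def\Mt{\widetilde{M}}
\DeclareMathOperator{\dev}{dev}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\Stab}{Stab}

\title[Essential semisimple actions]{Closed Lorentzian manifolds with an essential conformal action of a semisimple Lie group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\bf Abstract.}
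We classify, up to global conformal equivalence, the smooth closed Lorentzian manifolds of dimension $n\geq3$ that carry an essential conformal action of a connected semisimple Lie group. For $n\geq 4$ they are all Kleinian, and are finitely covered by $\Sph^1\times\#_g(\Sph^1\times\Sph^{n-2})$ for some $g\geq0$. Both conclusions fail in dimension three, where the list contains gluings of anti-de Sitter pieces.

\tableofcontents

\section{Introduction}
By the theorem of Ferrand and Obata \cite{Fe,Ob}, the round sphere is the only closed Riemannian manifold whose conformal group is essential. The search for a Lorentzian analogue goes back to D'Ambra and Gromov \cite{DG}, and has a local and a global side. The local side is the Lorentzian Lichnerowicz conjecture, which predicts conformal flatness. The global side asks for a list of the manifolds. Frances \cite{F1} showed that such a list has to be long: for every $g\geq1$ he built infinitely many essential structures on $\Sph^1\times\#_g(\Sph^1\times\Sph^{n-2})$. They all carry an essential action of a group locally isomorphic to $\SL(2,\R)$.

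For semisimple groups the local side was settled by Pecastaing \cite{P1}. The global side is known when the group is large. If it contains, up to local isomorphism, $\SO(2,k)$, $\SO(1,k)\times\SO(1,k')$ or $\mathsf{SU}(1,k)$ with $k,k'\geq 2$, then the manifold is a quotient of the universal cover of the Einstein universe. This is due to Frances and Zeghib \cite{FZ}, who built on work of Bader and Nevo \cite{BN}, to Bader, Frances and Melnick \cite{BFM}, and to Pecastaing \cite{P1}. These results leave out the groups $\SO(1,k)$, and above all $\SL(2,\R)$, for which incomplete examples exist. A global classification in that case was described as implausible in \cite{P1}. Later, Pecastaing suggested that one might exist, because the holonomy centralizes a non-compact simple group \cite[\S1.3]{P2}. The present article gives this classification.

Recall that a group of conformal transformations is \emph{essential} when no metric of the conformal class is invariant under it. We write $\Et$ for the universal cover of the Einstein universe, that is, $\R\times\Sph^{n-1}$ with the conformal class of $-dt^2+g_{\Sph^{n-1}}$. A manifold is \emph{Kleinian} if it is conformally equivalent to $\Gamma\backslash\Omega$, where $\Omega\subset\Et$ is open and connected and $\Gamma\subset\Conf(\Et)$ acts freely and properly discontinuously on $\Omega$. Manifolds and metrics are $C^\infty$, and closed manifolds are connected.

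Our main result is the following. The four families are defined precisely in Section~\ref{models}.

\begin{theo}\label{main}
A closed Lorentzian manifold $M$ of dimension $n\geq3$ admits an essential conformal action of a connected semisimple Lie group if and only if it is conformally equivalent to one of the following:
\begin{enumerate}
\item a manifold \emph{of Einstein type}: a quotient of $\Et$ by a virtually cyclic group centralizing a copy of $\slt$;
\item a \emph{Hopf} or a \emph{twisted Hopf} manifold: a quotient of one of two explicit domains by a virtually cyclic group centralizing $\so(1,2)$;
\item for $n\geq4$, a \emph{Fuchsian} manifold $M(\Delta,\rho)$, given by an admissible discrete subgroup $\Delta$ of $\widetilde{\SL}(2,\R)$ and a homomorphism $\rho:\Delta\to\OO(n-2)$;
\item for $n=3$, a \emph{folded} manifold: a union of finitely many anti-de Sitter manifolds $\Delta_i\backslash\widetilde{\SL}(2,\R)$, with $\Delta_i$ admissible, glued along the tori of their conformal boundaries.
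\end{enumerate}
\end{theo}

In dimension at least four it follows that, up to finite covers, there are no topological types besides $\Sph^1\times\Sph^{n-1}$ and those found by Frances.

\begin{cor}\label{top}
Let a connected semisimple Lie group $G$ act conformally, essentially and with discrete kernel on a closed Lorentzian manifold $M$ of dimension $n\geq3$.
\begin{enumerate}
\item If $n\geq4$, then $M$ is Kleinian, and a finite cover of $M$ is homeomorphic to $\Sph^1\times\#_g(\Sph^1\times\Sph^{n-2})$ for some $g\geq0$. For $g=0$ the connected sum means $\Sph^{n-1}$.
\item If $G$ has a non-compact simple factor not locally isomorphic to $\SL(2,\R)$, then $M$ belongs to one of the first two families.
\end{enumerate}
\end{cor}

Dimension three behaves differently.

\begin{cor}\label{three}
Let $g\geq2$ and let $e$ be an even integer with $|e|\leq2g-2$. The oriented circle bundle of Euler number $e$ over the closed oriented surface of genus $g$ carries a non-Kleinian Lorentzian conformal structure with an essential action of $\PSL(2,\R)$.
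\end{cor}

The point of Theorem~\ref{main} is that the list is complete. Einstein quotients and Hopf manifolds are classical. The Fuchsian manifolds are variants of those of Frances \cite{F1,F2}. The fourth family is assembled from the same pieces, in the pattern of the folded hyperbolic surfaces studied in \cite{GKW}. We have not found the twisted Hopf manifolds in the literature. The proof takes conformal flatness from \cite{P1} and the treatment of compact centralizers from \cite{FZ}. The argument of Section~\ref{radial} is in the spirit of Fried's theorem on similarity manifolds \cite{Fr}, and its closed orbits correspond to the compact conical orbits of \cite{P1}.

\subsection{Organization of the article}
Section~\ref{prelim} reduces the problem to three cases, according to an embedding of $\slt$ in $\so(2,n)$. Section~\ref{models} constructs the four families. Section~\ref{radial} studies a contracting flow attached to the standard embedding of $\so(1,2)$. Theorem~\ref{main} is proved in Section~\ref{ident}, and the corollaries in Section~\ref{topology}.

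\section{Preliminaries}\label{prelim}
Throughout, $H=\widetilde{\SL}(2,\R)$ and $Z\simeq\Z$ is its center. The group $H$ is torsion-free.

\subsection{Reduction to $H$}
We use the following results of Pecastaing.

\begin{theo}[{\cite[Theorem 1 and Section 2]{P1}}]\label{pec}
Let $H$ act conformally and non-trivially on a closed Lorentzian manifold $M$ of dimension at least $3$. The following are equivalent: $H$ is essential; the identity component of $\Conf(M)$ is essential; the action of $H$ is not everywhere locally free. When they hold, $M$ is conformally flat.
\end{theo}

Compact groups are inessential. So if a connected semisimple group acts essentially on $M$, one of its non-compact simple factors acts non-trivially, and its Lie algebra contains $\slt$. Thus $H$ acts essentially on $M$, and $M$ is conformally flat.

\subsection{Developing map}
Let $Q$ be the quadratic form of $\R^{2,n}$, with two negative directions, and $\langle\cdot,\cdot\rangle$ its polarization. The space $\Eh\simeq\Sph^1\times\Sph^{n-1}$ of isotropic half-lines is covered by $\Et$. The group $\Conf(\Et)$ consists of the lifts of the elements of $\OO(2,n)$. We use homogeneous coordinates on $\Et$ through this covering.

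By Liouville's theorem, there is a conformal local diffeomorphism $\dev:\Mt\to\Et$ which is equivariant under a holonomy homomorphism $\pi_1(M)\to\Conf(\Et)$. Let $\Gamma$ be the image of this homomorphism. The action of $H$ lifts to $\Mt$ and commutes with $\pi_1(M)$. Its vector fields are pulled back from a subalgebra $\mathfrak h\simeq\slt$ of $\so(2,n)$. Hence $\dev$ is $H$-equivariant and $\Gamma$ centralizes $\mathfrak h$.

\subsection{Walls and chambers}
Suppose that $\Gamma$ preserves, up to sign, a linear form $f$ dual to a non-isotropic vector. The components of $\dev^{-1}\{f=0\}$ are called \emph{walls}, and those of its complement \emph{chambers}. A wall is adjacent to exactly two chambers, on which $f$ has opposite signs. The walls project onto a compact embedded hypersurface of $M$. Cutting $M$ along it gives the manifolds with boundary $\Stab(C)\backslash\overline C$, where $C$ is a chamber and $\Stab(C)$ is its stabilizer in $\pi_1(M)$. In particular, $\Stab(C)$ acts cocompactly on $\overline C$.

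\begin{lemm}\label{inj}
If $\dev$ is injective on a dense open subset of an open set $O\subset\Mt$, it is injective on $O$. If it is injective on a chamber $C$, it is injective on $\overline C$.
\end{lemm}
\begin{proof}
Two distinct points with the same image have disjoint neighborhoods mapped diffeomorphically onto the same ball. In the first case, the traces of the dense open set on these neighborhoods have images that meet. In the second, the two half-neighborhoods contained in $C$ have the same image, because $f$ has constant sign on $C$.
\end{proof}

\subsection{Pairing of the weights}
Write $\R^{2,n}=V\oplus V'$, where $V'$ is the space of vectors killed by $\mathfrak h$ and $V$ is the sum of the non-trivial irreducible submodules. This sum is orthogonal.

\begin{lemm}\label{cases}
One of the following holds.
\begin{enumerate}
\item The centralizer of $\mathfrak h$ in $\OO(2,n)$ is compact.
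\item $V=\R^{1,2}$, $\mathfrak h=\so(1,2)$, and the centralizer is $\{\pm1\}\times\OO(1,n-2)$.
\item $V=(\mathrm M_2(\R),-\det)$, $\mathfrak h$ acts by right multiplication, and the centralizer is $\SL(2,\R)\times\OO(n-2)$, with the first factor acting by left multiplication.
\end{enumerate}
\end{lemm}
\begin{proof}
The form $Q$ pairs the weight $\lambda$ of $\mathfrak h$ only with $-\lambda$. So the sum of the positive weight spaces is isotropic, and has dimension at most $2$. The irreducible module $V_d$ of dimension $d$ has $\lfloor d/2\rfloor$ positive weights. For $d$ even it is symplectic, and therefore has even multiplicity. Hence $V$ is $V_3$, $V_5$, $V_3\otimes\R^2$ or $V_2\otimes\R^2$.

If $V=V_3$ has one negative direction, we are in case (2). Otherwise $V$ has two negative directions and $V'$ is positive definite. The centralizer in $\OO(V)$ is then $\{\pm1\}$ for $V_3$ and $V_5$. It is $\OO(2)$ for $V_3\otimes\R^2$, since an indefinite form on $\R^2$ would give three negative directions. On $V_2\otimes\R^2$ the form is a product of two symplectic forms, which is case (3).
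\end{proof}

\section{Actions of $H$ on the model manifolds}\label{models}
On each manifold below, $H$ acts conformally and non-trivially, and the action is not everywhere locally free. By Theorem~\ref{pec} it is essential. This will prove the ``if'' part of Theorem~\ref{main}.

\subsection{Manifolds of Einstein type}
These are the closed manifolds $\Gamma\backslash\Et$, where $\Gamma$ acts freely and properly discontinuously and centralizes a copy of $\slt$. As $\Et$ has two ends, $\Gamma$ is virtually cyclic. A hyperbolic element of $\slt$ has an isotropic eigenvector, so its vector field has a zero.

\subsection{Hopf and twisted Hopf manifolds}\label{hopf}
Take coordinates $(u,v,w)$ with $w\in\R^{1,n-1}$ and $Q=-uv+Q(w)$. Let $w_0$ be the time coordinate of $w$, and put $d_s(u,v,w)=(e^su,e^{-s}v,w)$. Let $O_+$ (resp.\ $O_-$) be the complement in $\R^{1,n-1}$ of the closed past (resp.\ future) causal cone. Define two open subsets of $\Eh$:
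\[
\Omega_{\mathrm H}=\{w\neq0,\ u>0\},\qquad
\Omega_{\mathrm{tw}}=\{w\in O_+,\ u>0\}\cup\{w\in O_-,\ v>0\}.
\]
The first is Minkowski space minus the origin. On $O_+\cap O_-$ we have $uv=Q(w)>0$, so the conditions $u>0$ and $v>0$ agree there. Hence the flow $d_s$ makes each domain a principal $\R$-bundle over the sphere $\Sph^{n-1}$ of half-lines $\R_{>0}w$. Both domains are invariant under $\SO_0(1,n-1)$.

Let $J_{\mathrm H}$ be the group generated by $\{d_s\}\times\OO(n-1)$ and the reflection $w_0\mapsto-w_0$. Define $J_{\mathrm{tw}}$ in the same way, with the reflection composed with the exchange of $u$ and $v$. These groups act properly and cocompactly on the corresponding domains. By a \emph{Hopf} (resp.\ \emph{twisted Hopf}) manifold we mean the quotient of $\Omega_{\mathrm H}$ (resp.\ $\Omega_{\mathrm{tw}}$) by a cocompact lattice of $J_{\mathrm H}$ (resp.\ $J_{\mathrm{tw}}$) which acts freely, and whose elements act by $\pm\mathrm{Id}$ on $\R^{1,2}\subset\R^{1,n-1}$. The group $\SO_0(1,2)$ acts on it with orbits of dimension at most two.

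\subsection{Admissible groups}\label{adm}
Now write $\R^{2,n}=\mathrm M_2(\R)\oplus\R^{n-2}$, with $Q=-\det+|x|^2$. We view a matrix as a map $\zeta\mapsto\alpha\zeta+\beta\bar\zeta$ of $\mathbb C$, so that $\det=|\alpha|^2-|\beta|^2$. Setting $\alpha=e^{it}$ gives
\[
\Et=\{(t,\beta,x): |\beta|^2+|x|^2=1\}.
\]
The group $H$ acts on the left and on the right. The rotation of angle $\theta$ acts by $(t+\theta,e^{i\theta}\beta,x)$ on the left and by $(t+\theta,e^{-i\theta}\beta,x)$ on the right. So the two actions agree on $Z$, and the preimage of $\SL(2,\R)\times\OO(n-2)$ in $\Conf(\Et)$ is $H\times\OO(n-2)$.

Let $\Db$ be the closed unit disc, and define $\varpi:\Et\to\Db$ by $\varpi=\beta/\bar\alpha=e^{it}\beta$. This map is invariant under right rotations. It carries the left action of $H$ to the action of $\PSL(2,\R)$ by homographies. The cylinder $T=\{x=0\}$ equals $\varpi^{-1}(\Sph^1)$ and corresponds to matrices of rank one. A line $\varpi^{-1}(\ell)\subset T$ corresponds to the matrices with a given image, and is one orbit of the right action. The complement of $T$ is equivariantly $H\times\Sph^{n-3}$.

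Fix a unit vector $x_0$, and let $P=\{x\in\R_{\geq0}x_0\}\simeq\R\times\Db$. This is the anti-de Sitter space $H$ together with its conformal boundary $T$. For a closed set $\Lambda\subset\Sph^1$ put
\[
\Omega_\Lambda=\Et\setminus\varpi^{-1}(\Lambda),\qquad P_\Lambda=P\setminus\varpi^{-1}(\Lambda).
\]
Recall that a Fuchsian group is convex cocompact if it acts cocompactly on the complement of its limit set in $\Db$. We say that a discrete subgroup $\Delta\subset H$ is \emph{admissible, with limit set} $\Lambda$, in either of the following cases:
\begin{itemize}
\item[(a)] $\Delta\cap Z\neq1$, and the image $\bar\Delta$ of $\Delta$ in $\PSL(2,\R)$ is a convex cocompact Fuchsian group with limit set $\Lambda\neq\emptyset,\Sph^1$;
\item[(b)] $\Lambda$ consists of two points, and $\Delta$ is a cocompact lattice in the stabilizer of $\Lambda$ in $H$.
\end{itemize}
In (b), the stabilizer contains $Z\times A$ with index two, where $A$ is a hyperbolic one-parameter subgroup.

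\begin{prop}\label{admissible}
Let $\Lambda\neq\emptyset,\Sph^1$ be a closed subset of $\Sph^1$, invariant under a subgroup $\Delta\subset H$. Then $\Delta$ acts properly discontinuously and cocompactly on $P_\Lambda$ if and only if it is admissible with limit set $\Lambda$. The action is then free.
\end{prop}
\begin{proof}
A properly discontinuous action of a torsion-free group is free. If $1\neq Z'\subset Z$, then $Z'\backslash P_\Lambda\to\Db\setminus\Lambda$ is a circle bundle. Now $\bar\Delta$ in case (a), and $A$ in case (b), act properly and cocompactly on $\Db\setminus\Lambda$. This proves sufficiency.

Conversely, suppose that $\Delta\backslash P_\Lambda$ is a compact manifold with boundary. Let $I$ be a component of $\Sph^1\setminus\Lambda$. The plane $\varpi^{-1}(I)$ covers a boundary component. This is a closed orientable surface on which the right rotations define a nowhere vanishing vector field, so it is a torus. Thus $\Delta$ contains $\Z^2$.

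Assume first that $\bar\Delta$ is discrete. It contains no $\Z^2$, so $\Delta\cap Z\neq1$. Therefore $\bar\Delta$ acts properly discontinuously and cocompactly on $\Db\setminus\Lambda$, and its limit set $\Lambda'$ lies in $\Lambda$. The quotient of $\Db\setminus\Lambda$ is compact and open in the connected Hausdorff quotient of $\Db\setminus\Lambda'$. Hence $\Lambda=\Lambda'$, and we are in case (a).

Assume now that $\bar\Delta$ is not discrete. The identity component of its closure is non-trivial and preserves $\Lambda$. It is therefore a hyperbolic or parabolic one-parameter group, or the stabilizer of a point of $\Sph^1$. As $\bar\Delta$ normalizes it, a subgroup $\Delta'\subset\Delta$ of index at most two lies in $Z\times B$, where $B$ is the group of maps $z\mapsto az+b$, $a>0$, in a half-plane model. Since $\Delta'$ contains $\Z^2$, the discrete group $\Delta'\cap B$ is non-trivial, hence infinite cyclic. It is normal in $\Delta'$. No non-trivial element of $B$ is conjugate in $B$ to its inverse, so it is central. Consequently $\Delta'$ is a cocompact lattice of $Z\times A$, for some one-parameter subgroup $A\subset B$. Its projection to $A$ is dense, so $\Lambda$ is $A$-invariant.

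If $A$ were parabolic, then $\infty\in\Lambda$, and $\operatorname{Im}z$ would be an unbounded continuous invariant function on $\Db\setminus\Lambda$. This contradicts cocompactness. So we may assume that $A$ fixes $0$ and $\infty$. It multiplies a rank one matrix whose image is one of its eigenlines by a positive scalar, so it fixes $\varpi^{-1}\{0,\infty\}$ pointwise. As $\Delta'\cap A\neq1$ acts freely on $P_\Lambda$, we get $0,\infty\in\Lambda$. Finally, the invariant function $\arg z$ must have compact range on $\Db\setminus\Lambda$. Hence $\Lambda=\{0,\infty\}$, and we are in case (b).
\end{proof}

\subsection{Fuchsian manifolds}
Let $n\geq4$, let $\Delta$ be admissible with limit set $\Lambda$, and let $\rho:\Delta\to\OO(n-2)$ be a homomorphism. The map $\Omega_\Lambda\to P_\Lambda$ that replaces $x$ by $|x|x_0$ is proper and equivariant. So the graph of $\rho$ acts freely, properly discontinuously and cocompactly on $\Omega_\Lambda$. The quotient is the \emph{Fuchsian manifold} $M(\Delta,\rho)$. The right action of $H$ descends to it, and has one-dimensional orbits in the image of $T\cap\Omega_\Lambda$.

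\subsection{Folded manifolds}
Let $n=3$. The reflection $\sigma:x\mapsto-x$ fixes $T$ pointwise, and $\Et=P\cup\sigma P$. Take finitely many \emph{pieces} $\Delta_i\backslash P_{\Lambda_i}$, with $\Delta_i$ admissible. Let $j$ be a fixed point free involution of the union of their boundary tori, induced on each torus by the left action of some $h\in H$. Glue the pieces by $j$. At a glued point we define a chart by the identity on one side and by $\sigma h^{-1}$ on the other. The transition maps lie in $H\times\langle\sigma\rangle$. When the result is connected, we call it a \emph{folded manifold}. The right action of $H$ descends to it, and has one-dimensional orbits in the tori.

\section{The radial flow}\label{radial}
In this section we assume that case (2) of Lemma~\ref{cases} holds. Write vectors as $(y,z)$, with $z\in V'=\R^{1,n-2}$ and $Q(y)=-y_0^2+y_1^2+y_2^2$. We use the walls and chambers of the linear form $y_0$. In $\Et$, the set $\{y_0=0\}$ is the union of the spheres $\{t=\pi/2+k\pi\}$, $k\in\Z$, which cut $\Et$ into \emph{slabs}. A point of a given slab is determined by
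\[
a=(y_1,y_2)/y_0\in\R^2,\qquad \xi=z/|y_0|\in V',\qquad\text{subject to }\ |a|^2+Q(\xi)=1 .
\]
The holonomy preserves $a$, and acts on $\xi$ through $\OO(V')$.

Let $W_M\subset M$ be the submanifold where $y_0\neq0$ and $a=(s,0)$ with $s>0$. Through $\xi$, it is locally modelled on the star-shaped domain
\[
U=\{\xi\in V': Q(\xi)<1\},
\]
with transition maps in $\OO(V')$. Let $X\in\mathfrak h$ be the boost $\dot y_0=y_1$, $\dot y_1=y_0$. Along $W_M$ it satisfies $\dot s=1-s^2$ and $\dot\xi=-s\xi$. So the field $Y=X/s$ is forward complete on $W_M$, and its flow $\varphi_t$ reads $\xi\mapsto e^{-t}\xi$. Since $X$ is complete on $\Mt$, we have:
\begin{itemize}
\item[$(*)$] $\xi$ maps each non-constant maximal trajectory of $Y$ in $\Mt$ onto the whole intersection of $U$ with an open half-line. Followed backwards, the $X$-orbit reaches $\{a=0\}$ if this half-line is spacelike. It reaches a wall, at a point with $y\neq0$, if the half-line is timelike.
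\end{itemize}

\begin{lemm}\label{attract}
Every forward trajectory of $Y$ in $W_M$ converges to a sink or to an attracting closed orbit.
\end{lemm}
\begin{proof}
First, we show that the closure $\mathcal O$ in $M$ of a forward trajectory lies in $W_M$. Fix a metric $g$ in the conformal class of $M$. Let $\nu:\Mt\to\R^{2,n}$ be the unique map such that $\nu(p)$ belongs to the half-line defined by $\dev(p)$ and $\nu^*Q=g$. It is equivariant under the holonomy. So $y\circ\nu$ is defined up to sign on $M$, and is bounded. Along the trajectory, $y_2=0$ and $y_1-y_0=(s-1)y_0\to0$. Hence $\mathcal O\subset W_M\cup F$, where $F=\{y=0\}$.

On $\mathcal O$, the continuous function $\mu=|(y_0+y_1)\circ\nu|$ vanishes exactly on $F$. Let $\delta$ be the distortion of $X$, defined by $\mathcal L_Xg=2\delta g$. Where $\mu>0$ we have
\[
X\cdot\log\mu=1+\delta .
\]
At a point $p$ above $F$, the flow of $X$ fixes both $p$ and the vector $\nu(p)$, so $\delta(p)=0$. By compactness there is $\varepsilon>0$ such that $\mu$ increases along the trajectory whenever $\mu\leq\varepsilon$. Thus $\mu$ is bounded below by a positive constant on $\mathcal O$, and $\mathcal O\cap F=\emptyset$.

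Second, let $K\subset W_M$ be the $\omega$-limit set of the trajectory. It is compact, and $Q(\xi)=0$ on it. A point of $K$ with $\xi=0$ is a sink, and then we are done. Otherwise $Y$ is a non-vanishing lightlike vector along $K$, for the flat metric of $W_M$. The bundle $TW_M/\R Y$ over $K$ has the invariant Euclidean subbundle $Y^\perp/\R Y$, on which $\varphi_t$ multiplies lengths by $e^{-t}$. The quotient $TW_M/Y^\perp$ is trivialized by the differential of $Q(\xi)$, and $\varphi_t$ acts on it by $e^{-2t}$. Hence $\varphi_{t_0}$ acts on $TW_M/\R Y$ with norm at most $1/4$, for some $t_0>0$.

It follows that, for transverse discs of a small uniform radius, the flow carries the disc at any $p\in K$ into the disc at $\varphi_{t_0}(p)$ by a $\frac12$-contraction. Take $p\in K$ recurrent under $\varphi_{t_0}$. A sufficiently late and close return gives a return map that contracts the disc at $p$ into itself. Its fixed point lies on an attracting closed orbit. The basin of this orbit is open and contains $p$, so it contains our trajectory.
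\end{proof}

For an isotropic vector $\eta\neq0$ of $V'$, put $U_\eta=\{\xi\in U:\langle\xi,\eta\rangle<0\}$. For a chamber $C$, put $C^\circ=C\cap\{a\neq0\}$. It is connected and dense in $C$, as $\{a=0\}$ has codimension two.

\begin{prop}\label{chamber}
The map $\dev$ is injective on the closure of every chamber $C$. Moreover, $C$ is of one of two kinds.
\begin{enumerate}
\item \emph{Full}: $\xi(C^\circ)=U$, and $\Stab(C)$ is finite.
\item \emph{Half}: $\xi(C^\circ)=U_\eta$, and $\Stab(C)$ is infinite cyclic. A generator $\gamma$ acts by $(y,z)\mapsto(y,Lz)$, where $L\eta=e^{\tau}\eta$ and $L\eta'=e^{-\tau}\eta'$, with $\tau>0$ and $\langle\eta,\eta'\rangle=-1$.
\end{enumerate}
\end{prop}
\begin{proof}
The rotations of the $(y_1,y_2)$-plane preserve $C$, so $C$ contains a component $W$ of the preimage of $W_M$. It covers a component $W_0$ of $W_M$. Basins are open and disjoint, so by Lemma~\ref{attract} $W_0$ is the basin of a single sink or closed orbit $c$. The flow pushes any loop of $W_0$ into a tubular neighborhood of $c$. Thus $\pi_1(c)\to\pi_1(W_0)$ is onto, and the preimage $\tilde c$ of $c$ in $W$ is connected.

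If $c$ is a sink, every trajectory of $W$ enters a small ball around the point $\tilde c$, on which $\xi$ is injective. Hence $\xi$ is injective on $W$, and $\xi(W)=U$ by $(*)$.

Suppose that $c$ is a closed orbit of period $\tau$. Take $p\in\tilde c$ and put $\eta'=\xi(p)$, a non-zero isotropic vector. The stabilizer of $\tilde c$ in $\pi_1(M)$ is generated by the element $\gamma$ with $\gamma p=\varphi_\tau(p)$. It preserves the sign of $y_0$, so it acts by $(y,z)\mapsto(y,Lz)$, and $L\eta'=e^{-\tau}\eta'$. Therefore $L$ has an isotropic eigenvector $\eta$ as in the statement, and it acts isometrically on the Euclidean space $\{\eta,\eta'\}^\perp$.

The map $\gamma^{-1}\varphi_\tau$ fixes $p$, and reads $e^{-\tau}L^{-1}$ in the chart $\xi$. This linear map fixes $\eta'$ and contracts $\eta^\perp$. So $\gamma^{-1}\varphi_\tau$ maps into itself a small transverse disc $D\ni p$, chosen so that $\xi(D)$ is a ball of $\eta'+\eta^\perp$. Each trajectory of $W$ meets some $\gamma^iD$, and hence meets $\gamma^iD$ for all large $i$. On $\gamma^iD$ we have $\langle\xi,\eta\rangle=-e^{-i\tau}$. This shows that $\xi(W)\subset U_\eta$. It also shows that two points with the same image under $\xi$ reach $\gamma^iD$ at the same time. As $\xi$ is injective on $\gamma^iD$, they coincide. Finally, if $\xi_0\in U_\eta$, then $(e^{-\tau}L^{-1})^i\xi_0$ tends to a positive multiple of $\eta'$. So the half-line through $\xi_0$ meets $\xi(\gamma^iD)$ for large $i$, and $\xi(W)=U_\eta$ by $(*)$.

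In both cases $\xi(W)$ contains a spacelike vector, so by $(*)$ the rotations have a fixed point in $\Mt$. The rotation of angle $2\pi$ covers the identity of $\Et$, and is therefore the identity of $\Mt$. It follows that $C^\circ$ is the product of a circle and its intersection with the preimage of $W_M$. This intersection is thus connected, and equals $W$. Hence $\dev$ is injective on $C^\circ$, and on $\overline C$ by Lemma~\ref{inj}. Moreover $\Stab(C)$ preserves $W$, and so preserves $\tilde c$. This gives the assertions on $\Stab(C)$.
\end{proof}

\section{Identification of the manifold $M$}\label{ident}
We now prove the ``only if'' part of Theorem~\ref{main}, following the three cases of Lemma~\ref{cases}.

\subsection{First case: compact centralizer}
We argue as in \cite{FZ}. The centralizer preserves a Riemannian metric on $\Eh$, whose lift to $\Et$ is $\Gamma$-invariant. Its pullback by $\dev$ descends to $M$, so it is complete. Hence $\dev$ is a covering map, and therefore a diffeomorphism. Thus $M$ is of Einstein type.

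\subsection{Second case: $V=\R^{1,2}$}
Let $\Pi$ be one of the spheres of $\{y_0=0\}\subset\Et$. On $\Pi$ the vector $z$ is non-zero and causal. It stays in one half of the causal cone, and consecutive spheres correspond to opposite halves. The subset $\Pi\cap\{y\neq0\}$, where $z$ is timelike, is connected and dense in $\Pi$.

First, we show that $\dev$ is injective. Let $C$ be a chamber that develops into a slab bounded by $\Pi$. By Proposition~\ref{chamber}, $\xi(C^\circ)$ either contains or misses the timelike half-cone that corresponds to $\Pi$. If it misses it, $C$ has no wall over $\Pi$, since a wall contains points with $y\neq0$. If it contains it, then $(*)$ and the rotations give $\dev(\overline C)\supset\Pi\cap\{y\neq0\}$. As $\dev$ is injective on $\overline C$, there is then exactly one wall of $C$ over $\Pi$.

So a full chamber has one wall over each boundary sphere of its slab, and a half chamber has a single wall. Since $\Mt$ is connected, the chambers form a chain and develop into distinct consecutive slabs. Hence $\dev$ is injective. We identify $\Mt$ with its image $\Omega$, and $\pi_1(M)$ with $\Gamma$.

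Second, the two kinds of chamber cannot both occur. If $C$ is full, then $\overline C$ is compact, because $\Stab(C)$ is finite. So it is a whole closed slab, and its walls are compact. The wall of a half chamber is preserved by an infinite group, so it is not compact. If all chambers are full, then $\Omega=\Et$ and $M$ is of Einstein type. Otherwise $\Omega$ consists of two half chambers $C_\pm$, on which $\pm y_0>0$, and of their common wall. It then projects injectively to $\Eh$, and we view $\Gamma$ in $\OO(2,n)$.

Third, we identify $\Omega$ in this last situation. Let $\gamma,L,\eta,\eta'$ be attached to $C_+$, and write $\xi(C_-^\circ)=U_{\eta_-}$. The vectors $\eta,\eta',\eta_-$ lie in the half of the causal cone that corresponds to the wall. As $\gamma$ preserves $C_-$, the map $L$ preserves the half-line of $\eta_-$. So we may assume that $\eta_-=\eta$ or $\eta_-=\eta'$. Put
\[
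u=-\langle z,\eta\rangle,\qquad v=-2\langle z,\eta'\rangle,
\]
and let $w$ be the component of $(y,z)$ orthogonal to $\eta$ and $\eta'$. These are coordinates as in Subsection~\ref{hopf}, with $w_0=y_0$, and $\gamma\in d_{-\tau}\OO(n-1)$.

We have $u>0$ on $C_+^\circ$. The same holds on $C_+$, because $u$ changes sign near each of its zeros in a slab. Similarly, on $C_-$ we have $u>0$ if $\eta_-=\eta$, and $v>0$ if $\eta_-=\eta'$. On the wall, $u,v\geq0$ and $w_0=0$. The two points of this sphere with $w=0$ are fixed by $\gamma$, so they are not in $\Omega$. Hence $w$ is spacelike and $u,v>0$ on the wall. Altogether, $\Omega\subset\Omega_*$, where $*=\mathrm H$ if $\eta_-=\eta$, and $*=\mathrm{tw}$ if $\eta_-=\eta'$.

The group $\langle\gamma\rangle=\Stab(C_+)$ has index at most two in $\Gamma$. So $\langle\gamma\rangle\backslash\Omega$ is compact and open in the connected manifold $\langle\gamma\rangle\backslash\Omega_*$. This gives $\Omega=\Omega_*$. An element of $\Gamma\setminus\langle\gamma\rangle$ acts by $-\mathrm{Id}$ on $V$. It normalizes $\langle\gamma\rangle$ and preserves the wall, so it permutes the half-lines of $\eta$ and $\eta'$. It sends the half-line of $\eta$ to that of $\eta_-$. Hence $\Gamma\subset J_*$, and $M$ is a Hopf or a twisted Hopf manifold.

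\subsection{Third case: $V=\mathrm M_2(\R)$}
We use the notation of Subsection~\ref{adm}. Here $\Gamma\subset H\times\OO(n-2)$, and the given action develops to the right action. This action is free on $\Et\setminus T$, so $\dev^{-1}(T)\neq\emptyset$ by Theorem~\ref{pec}.

\begin{lemm}\label{ads}
The map $\dev$ sends each component of $\Mt\setminus\dev^{-1}(T)$ diffeomorphically onto a component of $\Et\setminus T$.
\end{lemm}
\begin{proof}
Pull back the vector fields of $\so(n-2)$ to $\Mt$. The group $\pi_1(M)$ acts on them through the compact group $\OO(n-2)$. So they are bounded for a Riemannian metric lifted from $M$, and hence complete. By Palais' theorem \cite{Pa}, a finite-dimensional Lie algebra of complete vector fields integrates to a group action. Thus the universal cover of $H\times\SO(n-2)$ acts on $\Mt$, and $\dev$ is equivariant.

This group is transitive on each component of $\Et\setminus T=H\times\Sph^{n-3}$. Its orbits in $\Mt\setminus\dev^{-1}(T)$ are therefore open, so they are the components, and each one covers its image. For $n\neq4$ the image is simply connected. For $n=4$, the rotation of angle $2\pi$ in $x$ covers the identity and fixes $\dev^{-1}(T)$, so it is the identity. Then $H\times\SO(2)$ itself acts, and it is simply transitive on the image. In all cases the covering is trivial.
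\end{proof}

Assume that $n\geq4$. Then $\dev^{-1}(T)$ has codimension at least two, so its complement is connected and dense. By Lemmas~\ref{ads} and~\ref{inj}, $\dev$ is injective. Its image is open, contains $\Et\setminus T$, meets $T$, and is invariant under the right action. So it is $\Omega_\Lambda$ for a closed set $\Lambda\neq\Sph^1$. If $\Lambda=\emptyset$, then $M$ is of Einstein type. Suppose that $\Lambda\neq\emptyset$. The group $\OO(n-2)$ fixes $T$ pointwise and $\Gamma$ acts freely, so $\Gamma$ is the graph of a homomorphism $\rho:\Delta\to\OO(n-2)$, with $\Delta\subset H$. As $\Omega_\Lambda\to P_\Lambda$ is proper, $\Delta$ acts properly discontinuously and cocompactly on $P_\Lambda$. By Proposition~\ref{admissible}, $M=M(\Delta,\rho)$.

Assume now that $n=3$, and use the walls and chambers of the linear form $x$. Every chamber $C$ has a wall. By Lemmas~\ref{ads} and~\ref{inj}, either $\dev$ or $\sigma\circ\dev$ identifies $\overline C$ with $P_{\Lambda}$, for a closed set $\Lambda=\Lambda(C)\neq\Sph^1$. If $\Lambda(C)=\emptyset$ for some $C$, its only wall is all of $T$. The same then holds for the adjacent chamber, so $\Mt=\Et$.

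Otherwise, note that $\Stab(C)$ preserves the sign of $x$. It therefore embeds in $H$, and it is admissible by Proposition~\ref{admissible}. So cutting $M$ along the image of the walls gives finitely many pieces $\Stab(C_i)\backslash\overline{C_i}$. Given a wall of $C_i$, the chamber on its other side is $\gamma C_k$, for some $k$ and some $\gamma\in\pi_1(M)$. The gluing along this wall is induced by the $H$-component of the holonomy of $\gamma^{-1}$, and the two chambers develop on opposite sides of $T$. Thus $M$ is a folded manifold. This completes the proof of Theorem~\ref{main}. \qed

\section{Topology}\label{topology}

\begin{proof}[Proof of Corollary~\ref{top}]
(1) The first three families are Kleinian by construction. To determine their topology we use the following remark. Let $N$ be a closed manifold, and let $c$ generate a proper cocompact action of $\Z$ on $\R\times N$ that preserves both ends. Suppose that $c$ maps $\{0\}\times N$ to a disjoint graph over $N$. Then the quotient is the mapping torus of the induced homeomorphism of $N$. If this homeomorphism is isotopic to the identity, the quotient is $\Sph^1\times N$.

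For a manifold of Einstein type, take for $c$ a high power of an element of infinite order, chosen in the identity component of $\Conf(\Et)$. Every conformal transformation maps $\{0\}\times\Sph^{n-1}$ to a compact spacelike hypersurface, which is a graph. A path from $c$ to the identity gives the isotopy. For a Hopf or twisted Hopf manifold, use the principal $\R$-bundle over $\Sph^{n-1}$, and take $c$ in $\{d_s\}\times\SO(n-1)$. In these cases $g=0$.

Consider $M(\Delta,\rho)$. The group $\Delta$ has a finite index subgroup $\langle c\rangle\times F$, where $F$ is free of rank $g\geq1$ and $\Sigma=F\backslash(\Db\setminus\Lambda)$ is a compact surface with boundary. Indeed, in case (a) we lift a free subgroup of finite index of $\bar\Delta$, and take $c\in Z$. In case (b) we take $F=\Delta\cap A$ and $c\in Z\times A$. Passing to finite index subgroups, we may assume that $\rho(F)\subset\SO(n-2)$, and that $\rho(c)$ lies in the identity component of the centralizer of $\rho(F)$.

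The right rotations make $F\backslash\Omega_\Lambda$ a principal $\R$-bundle over a closed manifold $N$. The element $c$ acts on it by a bundle automorphism. Since $Z$ acts by right rotations, $c$ induces a map of $N$ isotopic to the identity. So the remark applies to a high power of $c$. Now $N$ is obtained from an oriented, hence trivial, $\Sph^{n-3}$-bundle over $\Sigma$ by collapsing the fibers over $\partial\Sigma$. It is thus homeomorphic to the boundary of the product of $\Sigma$ and an $(n-2)$-ball. This product is an orientable handlebody with $g$ handles of index one, so $N\simeq\#_g(\Sph^1\times\Sph^{n-2})$.

(2) The holonomy of a Fuchsian or folded manifold contains an element whose $H$-component projects to a hyperbolic element of $\PSL(2,\R)$. Its hyperbolic Jordan part in $\OO(2,n)$ has centralizer $\mathfrak{gl}(2,\R)\oplus\so(n-2)$ in $\so(2,n)$. The Lie algebra of $G$ embeds in this centralizer, so its non-compact simple factors can only be $\slt$.
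\end{proof}

\begin{proof}[Proof of Corollary~\ref{three}]
Cut the surface into $2g-2$ pairs of pants. Give each one a sign, so that the Euler characteristics $\chi_\pm$ of the positive and negative parts satisfy $\chi_+-\chi_-=e$. Insert signed annuli along the cutting curves, so that adjacent parts have opposite signs and there are at least three parts. Realize each part as $\Sigma_i=\bar\Delta_i\backslash(\Db\setminus\Lambda_i)$, with $\bar\Delta_i$ convex cocompact and all peripheral geodesics of length $1$. We require the orientation coming from $\Db$ to agree with that of the surface exactly on the positive parts.

Let $\Delta_i$ be the full preimage of $\bar\Delta_i$ in $H$. The piece $\Delta_i\backslash P_{\Lambda_i}$ is a circle bundle over $\Sigma_i$, oriented by the right rotations, and its interior is the unit tangent bundle. Since the peripheral lengths agree, adjacent pieces can be glued by elements of $H$. These preserve the orientation of $\Sph^1$, which is consistent with the alternation of signs. We obtain a folded manifold $M$, which is an oriented circle bundle over the given surface. The center $Z$ acts trivially on it, so $\PSL(2,\R)$ acts essentially.

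Over a closed funnel, the sections invariant under the corresponding hyperbolic one-parameter group form a single homotopy class. This class is respected by the gluings. Over the peripheral geodesic it contains the unit normal field. By the Poincar\'e--Hopf theorem, the Euler number of the piece relative to these sections is $\chi(\Sigma_i)$. So $M$ has Euler number $\chi_+-\chi_-=e$.

Suppose that $M$ were Kleinian, say $M=\Gamma\backslash\Omega$. After moving $\Omega$ by an element of $\Conf(\Et)$, the covering $\Mt\to\Omega$ would be $\dev$. Then $\Omega\setminus T=\Et\setminus T$ would have two components, and $M$ would have at most two pieces. This contradicts the construction.
\end{proof}

\end{document}
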